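\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[all]{xy}
\usepackage[T1]{fontenc}
\usepackage{relsize}
\usepackage[bbgreekl]{mathbbol}
\DeclareSymbolFontAlphabet{\mathbb}{AMSb}
\DeclareSymbolFontAlphabet{\mathbbl}{bbold}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Prism}{{\mathlarger{\mathbbl{\Delta}}}}
\newcommand{\XP}{X^{\Prism}}
\newcommand{\XB}{\overline{X}{}^{\Prism}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fS}{\mathfrak{S}}
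\newcommand{\fm}{\mathfrak{m}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\im}{im}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
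\begin{document}

\title{De Rham representations and admissible crystals on the prismatization of $\mathcal{O}_K$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=\Spf(\cO_K)$. We call a quasi-coherent complex on $\XP$ admissible if its Sen operator is Fredholm on the closed fiber of the Hodge--Tate locus. We prove that a lattice in a $p$-adic representation of $G_K$ is de Rham if and only if it is the \'etale realization of an admissible crystal with a Frobenius of finite height. The prismatic cohomology of every regular proper flat formal scheme over $\cO_K$ is such a crystal. As a consequence, its Breuil--Kisin cohomology modulo $p^n$ is finitely generated up to bounded $u$-torsion and is a Breuil--Kisin module for the \'etale cohomology of the generic fiber, with no hypothesis on the reduction.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

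Let $K$ be a $p$-adic field, that is, a complete discretely valued field of characteristic $0$ whose residue field $k$ is perfect of characteristic $p$. Put $X=\Spf(\cO_K)$.

Drinfeld \cite{Dri} and Bhatt--Lurie \cite{BLa,BLb} realize prismatic crystals on $X$ as quasi-coherent complexes on a stack $\XP$. On the Hodge--Tate locus of this stack, a crystal is a module with a Sen operator \cite{BLa,AHLB}. Liu \cite{Liu24} extended the Sen operator to nilpotent thickenings of that locus, and matched perfect complexes on them, up to isogeny, with \emph{nearly} de Rham $B^+_{\dR,n}$-representations; see also \cite{GMW,Liu25}. On the whole of $\XP$, Bhatt and Scholze \cite{BS23} proved that vector bundles with a Frobenius isogeny are the same as lattices in crystalline representations. Du and Liu \cite{DL} reached semistable lattices by passing to the logarithmic site. Recently Hauck \cite{Hau} embedded de Rham representations into vector bundles on a rational analytic stack, built from the analytic prismatization of \cite{ALBRCS}.

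One may ask whether lattices in arbitrary de Rham representations can be recognized on $\XP$ itself. By \cite{BS23}, vector bundles cannot do this. Geometry points the same way. The prismatic cohomology of a scheme with bad reduction is a crystal on $X$, but it is in general not a perfect complex, even for $\Spf(\cO_L)$ with $L/K$ ramified. We answer the question by replacing perfectness with a finiteness condition on the Sen operator.

Let $(\fS,E(u))$ be the Breuil--Kisin prism attached to a uniformizer $\pi$. Let $F$ be the Frobenius of $\XP$ and $\cI$ the ideal of the Hodge--Tate locus. For $M\in\cD(\XP)$, the Sen operator $\Theta$ acts on $M(\fS)\otimes_{\fS}k$, and
\[
\Xi=\Theta^p-E'(\pi)^{p-1}\Theta
\]
is locally nilpotent on its cohomology.

\begin{definition}\label{def.main}
Let $M\in\cD(\XP)$.
\begin{itemize}
\item $M$ is \emph{admissible} if $M(\fS)\otimes_{\fS}k$ is bounded below and $\Xi$ has finite dimensional kernel on each of its cohomology groups.
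\item A \emph{Frobenius} on $M$ is a map $\varphi\colon M\to F_*(\cI^aM)$ for some $a\in\Z$. It has \emph{finite height} if for some $b\geq a$ the natural map $F_*(\cI^bM)\to F_*(\cI^aM)$ factors through $\varphi$.
\item The \emph{\'etale realization} $T(M)$ of $(M,\varphi)$ is the fiber of $\varphi-1$ on $M(\Ainf)[1/\xi]^{\wedge}_p$.
\end{itemize}
\end{definition}

Prismatic $F$-crystals in vector bundles are admissible and have finite height. Our main result says that these two properties alone cut out the de Rham representations.

\begin{theorem}[Theorems \ref{thm.deRham} and \ref{thm.converse}]\label{intro.main}
\leavevmode
\begin{enumerate}
\item Let $M$ be admissible with a Frobenius of finite height. Then each $H^j(T(M))$ is a finitely generated $\Z_p$-module with a continuous action of $G_K$, and $H^j(T(M))[1/p]$ is de Rham.
\item Every $G_K$-stable lattice in a de Rham representation is isomorphic to $T(M)$ for some admissible $M$ with a Frobenius of finite height.
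\end{enumerate}
\end{theorem}

\begin{remark}
There is no restriction on $p$, on the ramification of $K$, on the Hodge--Tate weights or on the inertial type. Neither condition can be dropped (Examples \ref{ex.one} and \ref{ex.two}). Part (2) uses the $p$-adic monodromy theorem and \cite{DL}, while part (1) uses neither. The crystal in (2) is not unique, and we do not claim an equivalence of categories.
\end{remark}

\subsection{Integral $p$-adic Hodge theory for regular models}
Breuil--Kisin cohomology is a perfect complex for smooth proper formal schemes \cite{BMS,BS22}, and there is a logarithmic version for log smooth ones \cite{KY}. For other models, the \'etale comparison theorem \cite[Theorem 9.1]{BS22} describes only the fixed points of Frobenius. Admissibility provides the missing finiteness for all regular models.

\begin{theorem}[Theorem \ref{thm.regular}]\label{intro.regular}
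Let $Y$ be a regular $p$-adic formal scheme, proper and flat over $\cO_K$. Let $\cE$ be a prismatic $F$-crystal in vector bundles on $Y$, with \'etale realization $\mathbb{L}$.
\begin{enumerate}
\item The direct image $M$ of $\cE$ on $\XP$ is admissible, its Frobenius has finite height, and $T(M)=\RG(Y_C,\mathbb{L})$.
\item For all $j$ and $n$, the $u$-power torsion of $H^j(\RG_{\Prism}(Y/\fS,\cE)/p^n)$ is killed by a fixed power of $u$. The quotient $\mathfrak{M}$ by this torsion is a finitely generated $\fS$-module, and there is a Frobenius equivariant isomorphism
\[
\mathfrak{M}\otimes_{\fS}W(C^\flat)\cong H^j(Y_C,\mathbb{L}/p^n)\otimes_{\Z_p}W(C^\flat).
\]
\end{enumerate}
\end{theorem}

\subsection{The method}
Theorem \ref{intro.main}(1) comes from two counting arguments.

The first takes place modulo $p$. An admissible crystal is dual to a complex with finitely generated cohomology over a noetherian ring $D$, which is a deformation of the ring of power series in $\Theta$. The functor $F_*$ multiplies ranks over $D$ by at least $p$, whereas finite height says that it does not increase them. So the ranks vanish, and $M(\fS)/p$ is finite up to bounded torsion. The term ``admissible'' is borrowed from the analogous duality of Schneider and Teitelbaum \cite{ST}. The role of Frobenius is modeled on Berthelot's Frobenius descent for arithmetic $D$-modules \cite{Bth}.

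The second argument bounds the cokernel of $\varphi^m$ on $H^{j+1}(\XP,M)$ from both sides. Put $V=H^j(T(M))[1/p]$, and let $e$ be the absolute ramification index of $K$. After a twist, an Euler characteristic computation shows that this cokernel has rank at least $me\dim V$. By finite height, it is detected on thickenings of the first $m$ Frobenius pullbacks of the Hodge--Tate locus. All but a bounded number of these contribute at most $e\dim_KH^1(G_K,V\otimes B^+_{\dR,r})$. Comparing the two bounds as $m\to\infty$ produces $\dim V$ de Rham periods.

The geometric input for finite height is the $F$-smoothness of regular rings, due to Bhatt and Mathew \cite{BM}. To handle semistable lattices we trade the log structure for an infinite root stack, a device also used in \cite{DY}.

\subsection*{Outline}
Section 2 collects the basic properties of admissible crystals. In Section 3 we show that direct images of $F$-crystals have finite height. Section 4 contains the first counting argument. Section 5 contains the second and proves Theorem \ref{intro.main}(1). In Section 6 we prove Theorems \ref{intro.regular} and \ref{intro.main}(2).

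\subsection*{Notations and conventions}
\begin{itemize}
\item $W=W(k)$ and $\fS=W[[u]]$, with $\varphi(u)=u^p$. The Eisenstein polynomial $E$ of $\pi$ is monic of degree $e$, and $\rho\colon\Spf(\fS)\to\XP$ is the associated flat cover.
\item $C$ is the completion of $\overline K$, $\fm\subset\cO_C^\flat$ is the maximal ideal, $\Ainf=W(\cO_C^\flat)$, and $\xi$ generates the kernel of $\Ainf\to\cO_C$. We map $\fS$ to $\Ainf$ by $u\mapsto[\pi^\flat]$, and put $B^+_{\dR,r}=\Ainf/\xi^r[1/p]$. For a formal scheme $Y$ over $\cO_K$, $Y_C$ is the geometric generic fiber, viewed as a diamond.
\item For a quasisyntomic ring $R$, we write $R^{\Prism}$ and $R^{\HT}$ for the prismatization and the Hodge--Tate stack of $\Spf(R)$. We identify $\cD(R^{\Prism})$ with the category of $(p,\cI)$-complete crystals \cite[Propositions 8.13 and 8.15]{BLb}. The value of $M$ on a prism $A$ is $M(A)$.
\item Functors on complexes are derived, including $M/p$ and $M/\cI$. We write $\cI^aM$ for $\cI^a\otimes M$, and $\bH^j(M)$ for $H^j(\XP,M)$. We put $\cI_m=\cI\otimes F^*\cI\otimes\cdots\otimes F^{(m-1)*}\cI$.
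\item Unless stated otherwise, lengths and ranks are taken over $W$, and $\chi$ is the alternating sum of the lengths of the cohomology groups.
\end{itemize}

\section{Admissible crystals}

\subsection{The closed fiber of the Hodge--Tate locus}
Let $Z=X^{\HT}\times_X\Spec(k)$. Its preimage under $\rho$ is the closed point, so the complex underlying $M|_Z$ is $M(\fS)\otimes_\fS k$. By \cite[Theorem 3.5.8]{BLa} and \cite[Theorem 2.5, Proposition 2.7]{AHLB}, $\cD(Z)$ is the category of complexes of $k[\Theta]$-modules on whose cohomology $\Xi$ is locally nilpotent, and
\begin{equation}\label{eq.sen}
\RG(Z,N\{i\})=\fib\bigl(\Theta+iE'(\pi)\colon N\to N\bigr).
\end{equation}
The image of $E'(\pi)$ in $k$ is $1$ if $e=1$ and $0$ otherwise, and $\Xi=\prod_{i=0}^{p-1}(\Theta+iE'(\pi))$. Hence
\begin{equation}\label{eq.detect}
H^j(N)=0\quad\text{if}\quad H^j(Z,N\{i\})=0\text{ for all }i.
\end{equation}
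The sheaf $\cO_Z$ is a perfect complex on $\XP$. So by derived Nakayama, a crystal $M$ is zero as soon as $\RG(\XP,M\otimes Q)=0$ for all perfect $Q$.

We call an $\fS$-module $H$ \emph{nearly finite} if it is killed by a power of $p$ and $u^cH$ is finitely generated for some $c$. Equivalently, $H$ is killed by a power of $p$, its $u$-power torsion is killed by a fixed power of $u$, and the quotient by this torsion is finitely generated. These modules form a Serre subcategory.

If $A$ is a prism that is flat over $\fS$ and $H$ is nearly finite, then $H\otimes_\fS A$ is derived complete. This applies to $\Ainf$ and to the terms of the \v Cech nerve of $\rho$. So if $N(\fS)$ has nearly finite cohomology, then $H^j(N(A))=H^j(N(\fS))\otimes_\fS A$, and the truncations of $N$ are again crystals. We refer to nearly finite modules with a descent datum as \emph{nearly finite crystals}. A perfect complex $Q$ on $\XP$ has \emph{finite length} if the cohomology of $Q(\fS)$ does.

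\begin{lemma}\label{lem.basic}
\leavevmode
\begin{enumerate}
\item A perfect complex $Q$ of finite length is a successive extension of shifts of the $\cO_Z\{i\}$. In particular $\chi(\RG(\XP,Q))=0$.
\item If $\cH$ is a nearly finite crystal, then $\bH^i(\cH)=0$ for $i\neq0,1$.
\item $M$ is admissible if and only if the groups $H^j(Z,M\{i\})$ are finite dimensional and vanish for $j\ll0$. This holds if the groups $H^j(X^{\HT},M\{i\}/p)$ have finite length and vanish for $j<0$.
\item If $M$ is admissible, then $\bH^j(M\otimes Q)$ has finite length for $Q$ of finite length, and $\bH^j(M)=\varprojlim_c\bH^j(M/(p^c,\cI^c))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Filtering by powers of $(p,u)$ reduces (1) to finite dimensional $k[\Theta]$-modules, where it follows from \eqref{eq.sen}.

For (2), the same filtration shows that the module $\cH/\cI^c\cH$ has cohomology in degrees $0$ and $1$, and that the transition maps are surjective on $\bH^1$. Now pass to the limit over $c$.

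For (3), a locally nilpotent operator with finite dimensional kernel has finite dimensional cokernel. So the first claim follows from \eqref{eq.sen} and \eqref{eq.detect}. Under the hypothesis of the second claim, the $p$-complete complex $\RG(X^{\HT},M\{i\})$ has finitely generated cohomology over $\cO_K$. Its base change to $k$ is $\RG(Z,M\{i\})$.

Finally (4) follows from (1), (3) and the Mittag-Leffler condition.
\end{proof}

\subsection{Frobenius structures}
Recall that $F^*\cO\{1\}=\cI^{-1}\{1\}$. So twisting $M$ by $\cO\{-s\}$ raises the integers $a$ and $b$ of Definition \ref{def.main} by $s$, and replaces $T(M)$ with $T(M)(-s)$. We may therefore always reduce to the following situation.

\begin{definition}
A Frobenius $\varphi\colon M\to F_*M$ is \emph{normalized} if it factors through $F_*(\cI M)$, and if $F_*(\cI^rM)\to F_*M$ factors through $\varphi$ for some, hence every, sufficiently large $r$.
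\end{definition}

For $Q$ perfect, the projection formula gives maps $\varphi\colon\bH^j(M\otimes Q)\to\bH^j(M\otimes F^*Q)$, which are semilinear over $W$.

\begin{lemma}\label{lem.iterate}
Let $\varphi$ be normalized, with $r$ as above. For $Q$ perfect and $m\geq1$, the image of $\varphi^m\colon\bH^j(M\otimes Q)\to\bH^j(M\otimes F^{m*}Q)$ contains the image of $\bH^j(\cI_m^rM\otimes F^{m*}Q)$.
\end{lemma}

\begin{proof}
For $m=1$, tensor the given factorization with $Q$. For $m>1$, put $Q'=\cI_{m-1}^r\otimes F^{(m-1)*}Q$, so that $\cI_m^r\otimes F^{m*}Q=\cI^r\otimes F^*Q'$. Apply the case $m=1$ to $Q'$, and then the inductive hypothesis.
\end{proof}

We say that a crystal $N$ is \emph{killed by a power of $\cI$} if $\cI^cN\to N$ is zero for some $c$. This property is stable under extensions. Modulo $p$ it is also stable under $F_*$, because there $F^*\cI=\cI^p$.

\section{Frobenius on direct images}

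\subsection{The Nygaard filtration with coefficients}
Write $\cN^{\geq*}$ for the Nygaard filtration on absolute prismatic cohomology, $\cN^i\Prism_R$ for its graded pieces, and $\overline{\Prism}_R\{i\}=\RG(R^{\HT},\cO\{i\})$. Following \cite{BM}, a quasisyntomic ring $R$ is \emph{$F$-smooth} if, for every $i$, the Nygaard filtration on $\Prism_R\{i\}$ is complete and the fiber of the divided Frobenius $\phi_i\colon\cN^i\Prism_R\to\overline{\Prism}_R\{i\}$ has $p$-complete Tor-amplitude in degrees $\geq i+2$. Regular noetherian rings, perfectoid rings, and $p$-completed filtered colimits of $F$-smooth rings are $F$-smooth \cite[Section 4]{BM}.

\begin{definition}
A $p$-complete $p$-torsion free ring $R$ is \emph{$d$-good} if the following hold.
\begin{itemize}
\item $R$ is a quotient of a ring $P=W(P_0)\langle y_1,\dots,y_s\rangle$, with $P_0$ a perfect $\Fp$-algebra, by an ideal that is locally on $\Spf(P)$ generated by a sequence which is regular modulo $p$.
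\item $\Omega^1_{(R/p)/\Fp}$ is locally generated by $d$ elements.
\item $R$ is $F$-smooth.
\end{itemize}
\end{definition}

A regular ring that is flat and topologically of finite type over $\cO_K$ is $d$-good for some $d$. The ring $\cO_K$ is $1$-good, and $p$-torsion free perfectoid rings are $0$-good.

\begin{lemma}\label{lem.good}
Let $R$ be $d$-good, and let $Q$ be a perfect complex on $R^{\HT}\otimes\Fp$.
\begin{enumerate}
\item $\phi_i$ is an isomorphism for $i>d$.
\item $Q$ lies in the thick subcategory generated by the $\cO\{i\}$, $i\in\Z$.
\item $\RG(R^{\HT},Q)$ is a perfect complex over $R/p$. Its formation commutes with base change along any map $R\to R'$ of good rings with $L_{R'/R}\otimes\Fp=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L$ be the $p$-completion of $L_{R/\Z_p}$, a perfect complex. By \cite[Sections 4.7 and 5.5]{BLa}, $\cN^i\Prism_R$ has a functorial finite filtration with graded pieces
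\begin{equation}\label{eq.pieces}
\wedge^jL[-j]\quad(0\leq j\leq i),\qquad\wedge^jL[-j-1]\quad(0\leq j<i).
\end{equation}
Likewise $\overline{\Prism}_R\{i\}$ has an exhaustive filtration with these pieces for all $j\geq0$. Modulo $p$, the complex $\wedge^jL[-j]$ lies in degrees $\leq d$. So the fiber of $\phi_i$ modulo $p$ lies in degrees $\leq d+2$, and also in degrees $\geq i+2$. This proves (1).

For (2), note that $\Spf(R)$ is locally the derived fiber of a map from $\Spf(P)$ to an affine space. Prismatization commutes with such fiber products, and the zero section of $(\mathbb{A}^1)^{\HT}$ is an affine morphism. Hence $R^{\HT}\to P^{\HT}$ is affine. Moreover $P^{\HT}$ is the classifying stack of $(\mathbb{G}_a^\sharp)^s\rtimes\mathbb{G}_m^\sharp$ over $\Spf(P)$ \cite[Section 9]{BLb}. Modulo $p$, the cohomology of $\mathbb{G}_a^\sharp$ is the fiber of a locally nilpotent operator, so it is conservative and commutes with colimits. The same holds for $\mathbb{G}_m^\sharp$ if all twists are used, as in \eqref{eq.detect}. Therefore the $\cO\{i\}$ are compact generators of $\cD(R^{\HT}\otimes\Fp)$. The complex $Q$ is dualizable, hence compact, and (2) follows from \cite{Nee}.

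By (2), it suffices to prove (3) for $Q=\cO\{i\}$. Modulo $p$ this line bundle depends only on the class of $i$ modulo $p$, so we may take $i>d$. Now use (1) and \eqref{eq.pieces}.
\end{proof}

For $Q$ a perfect complex on $R^{\Prism}$, put
\[
\cN^{\geq r}(R,Q)=\lim_S\ \cN^{\geq r}\Prism_S\otimes_{\Prism_S}Q(\Prism_S),
\]
where $S$ runs over $p$-torsion free quasiregular semiperfectoid $R$-algebras. By quasisyntomic descent, this limit is computed by the \v Cech nerve of any cover of $R$ by such an $S$, and $\cN^{\geq0}(R,Q)=\RG(R^{\Prism},Q)$. Since $\Prism_S/\cN^{\geq1}\Prism_S=S$, the complexes $Q(\Prism_S)\otimes_{\Prism_S}S$ descend to a perfect complex $Q_0$ over $R$. The $i$th graded piece of $\cN^{\geq*}(R,Q)$ is $Q_0\otimes_R\cN^i\Prism_R$.

\begin{proposition}\label{prop.nygaard}
Let $R$ be $d$-good and $r>d$. For every perfect $Q$, Frobenius induces an isomorphism $\cN^{\geq r}(R,Q)\to\RG(R^{\Prism},\cI^rF^*Q)$.
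\end{proposition}

\begin{proof}
Suppose first that $Q=\cO\{i\}$. As $r$ varies, both sides form complete filtrations, the left one by $F$-smoothness. On the $j$th graded pieces the map is $Q_0\otimes\phi_j$. So the claim follows from Lemma \ref{lem.good}(1).

The complexes $Q$ for which the claim holds form a thick subcategory. Modulo $p$ we have $\cI\cong\cO\{1-p\}$, so this subcategory contains $\cO\{i\}/(p,\cI)$. By Lemma \ref{lem.good}(2) it contains $Q/(p,\cI)$ for every perfect $Q$, and hence $Q/(p^c,\cI^c)$. Both sides commute with the limit over $c$.
\end{proof}

For $R=\Z_p$, compare \cite[Theorem 3.6.7]{BLa}.

\subsection{Direct images of $F$-crystals}
\begin{construction}\label{con.push}
Let $R^\bullet$ be a cosimplicial $\cO_K$-algebra whose terms are $d$-good for a single $d$. Write $f\colon(R^\bullet)^{\Prism}\to\XP$ for the structure maps. Let $\cE$ be a compatible system of prismatic $F$-crystals in vector bundles on the $R^\bullet$, with \'etale realization $\mathbb{L}$. Choose $a\leq b$ with $\cI^b\cE\subset F^*\cE\subset\cI^a\cE$. From now on $f_*$ includes the totalization. Put $M=f_*\cE$. The Frobenius of $\cE$ induces a Frobenius
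\[
\varphi\colon M\to f_*F_*(\cI^a\cE)=F_*(\cI^aM).
\]
\end{construction}

\begin{proposition}\label{prop.push}
In the above situation:
\begin{enumerate}
\item $\varphi$ has finite height;
\item modulo $p$, the cone of $\varphi$ is killed by a power of $\cI$;
\item $T(M)/p^n=\Tot\RG(\Spf(R^\bullet)_C,\mathbb{L}/p^n)$ for all $n$, compatibly with the actions of $G_K$.
\end{enumerate}
\end{proposition}

\begin{proof}
After a twist we may assume $a=0$. Let $r=d+1$, and let $\rho_S\colon\Spf(\Prism_S)\to\XP$ be the natural maps. Define
\[
\cN^{\geq r}M=\Tot\ \lim_S\ \rho_{S*}\bigl(\cN^{\geq r}\Prism_S\otimes_{\Prism_S}\cE(\Prism_S)\bigr).
\]
With $r$ replaced by $0$, this formula gives $M$. The Frobenius maps of the rings $\Prism_S$ give a commutative square
\[
\xymatrix{\cN^{\geq r}M\ar[r]\ar[d]_{\alpha}&M\ar[d]^{\varphi}\\ F_*f_*(\cI^rF^*\cE)\ar[r]&F_*M.}
\]
Tensor $\alpha$ with a perfect complex $Q$ and take global sections. The result is the totalization of the maps of Proposition \ref{prop.nygaard} for $\cE\otimes f^*Q$. Hence $\alpha$ is an isomorphism. The map $F_*(\cI^{b+r}M)\to F_*M$ factors through the bottom arrow, hence through $\varphi$. This proves (1).

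Modulo $p$, the cones of both horizontal arrows are killed by a power of $\cI$. For the bottom one this holds because $\cI^{b+r}\cE\subset\cI^rF^*\cE$. For the top one it holds because $\cN^i\Prism_S$ is an $S$-module and the prismatic ideal maps to $pS$. This proves (2).

For (3), compute $M$ using \v Cech nerves of covers by rings $S$ as above. Modulo $(p,\cI)$ all terms lie in degree $0$, so the totalizations commute with flat base change. We have $\Spf(\Prism_S)\times_{\XP}\Spf(\Ainf)=\Spf(\Prism_{S'})$ with $S'=S\widehat\otimes_{\cO_K}\cO_C$. Thus $M(\Ainf)$ is an iterated totalization of the modules $\cE(\Prism_{S'})$. Modulo $p^n$, inverting $\xi$ commutes with these totalizations for the same reason. By \cite[Corollary 3.7]{BS23}, the fiber of $\varphi-1$ on $\cE(\Prism_{S'})/p^n[1/\xi]$ is the cohomology of $\mathbb{L}/p^n$ on the generic fiber of $S'$. We conclude by $v$-descent \cite[Section 14]{Sch}.
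\end{proof}

\section{Finiteness of admissible crystals}

In this section we work on $\XB=\XP\otimes\Fp$, with its cover $\rho\colon\Spf(k[[u]])\to\XB$. The substack $Z$ is an effective Cartier divisor in $\XB$. Its ideal $\cJ$ satisfies $\rho^*\cJ=(u)$, $\cI=\cJ^e$ and $F^*\cJ=\cJ^p$. An object $N\in\cD(\XB)$ is admissible if $N|_Z$ satisfies the conditions of Definition \ref{def.main}. We write $N\geq a$ if $N|_Z$ lies in degrees $\geq a$.

\subsection{The dual of a crystal}
\begin{construction}
Put $\cA=\rho_*\cO$. For $N\in\cD(\XB)$ put
\[
N^*=\RHom(N,\cA)=\RHom_{k[[u]]}(\rho^*N,k[[u]]).
\]
This complex is derived $u$-complete, and $N^*/u$ is the $k$-linear dual of $N|_Z$. So $N^*$ lies in degrees $\leq-a$ if $N\geq a$. It is a left module over $D=\cA^*$, which receives a map from $k[[u]]$.
\end{construction}

\begin{lemma}\label{lem.D}
The ring $D$ is discrete, $u$-adically complete, and left and right noetherian. The element $u$ is a nonzerodivisor, and there is an automorphism $\sigma$ of $D$ with $xu=u\sigma(x)$ for all $x$. The quotient $\overline D=D/uD$ is the $\Xi$-adic completion of $k[\Theta]$. It is a finite product of discrete valuation rings, which $\sigma$ permutes transitively.
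\end{lemma}

\begin{proof}
The restriction $\cA|_Z$ represents the functor $\Hom_k(-,k)$ on $\cD(Z)$. So it is the $\Xi$-power torsion submodule of $\Hom_k(k[\Theta],k)$, and its endomorphism ring is the $\Xi$-adic completion of $k[\Theta]$. This ring is the derived quotient $D/u$. Hence $D$ is discrete, $u$-torsion free and $u$-adically complete.

The endomorphism $u$ of $\cA$ is an isomorphism $\beta\colon\cA\to\cJ\otimes\cA$ followed by the natural map to $\cA$. So we may take $\sigma(x)=\beta^{-1}(1\otimes x)\beta$. The associated graded ring of $D$ is a skew polynomial ring over $\overline D$, so $D$ is noetherian.

If $e>1$, then $\overline D=k[[\Theta]]$. If $e=1$, then $\overline D=\prod_{i\in\Fp}k[[\Theta-i]]$. In this case $\cJ=\cI$, and tensoring with it shifts $\Theta$ by $1$.
\end{proof}

For a finitely generated $\overline D$-module, we define its total rank to be the sum of its ranks over the factors of $\overline D$. For a finitely generated $D$-module $P$, let $\rk P$ be the total rank of $P/uP$ minus that of $P[u]$. By the snake lemma, $\rk$ is additive. It vanishes on modules killed by $u$, hence on $u$-power torsion modules. Let $\overline P$ be the quotient of $P$ by its $u$-power torsion, which is killed by a fixed power of $u$ since $D$ is noetherian. Then $\rk P$ is the total rank of $\overline P/u\overline P$, so $\rk P\geq0$. If $\rk P=0$, then $\overline P/u\overline P$ is finite dimensional, and $P$ is nearly finite over $k[[u]]$ by Nakayama's lemma.

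\subsection{The effect of Frobenius}
Put $B=(F_*\cA)^*$. It is a $D$-bimodule, with the right action defined through $F_*$. Since $F_*\cA=\rho_*\varphi_*\cO\cong\cA^{\oplus p}$, it is free of rank $p$ as a left module.

\begin{lemma}\label{lem.dual}
If $N\geq a$, then $F_*N\geq a$. If $N$ is admissible, then each $H^j(N^*)$ is finitely generated over $D$, and the natural map $B\otimes_DN^*\to(F_*N)^*$ is an isomorphism.
\end{lemma}

\begin{proof}
We have $\RG(Z,(F_*N)\{i\})=\RG(\XB,N/\cJ^p\otimes F^*\cO\{i\})$. The right side is a successive extension of complexes $\RG(Z,N\{i'\})$. So the first claim follows from \eqref{eq.sen} and \eqref{eq.detect}.

Let $N\geq a$ be admissible. Choose finitely many linear forms on $H^a(N|_Z)$ that are jointly injective on the kernel of $\Xi$. They lift to $H^{-a}(N^*)$, because $N^*$ lies in degrees $\leq-a$. The resulting map $N\to\cA^{\oplus s}[-a]$ is injective on $H^a(-|_Z)$, since it is injective on the kernel of the locally nilpotent operator $\Xi$. As $\cA$ is admissible, the fiber $N'$ of this map is admissible, and $N'\geq a+1$.

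Iterating, we find for each $c$ a map $N_c\to N$ with $N_c\geq c$, whose cone is a successive extension of finitely many shifts of $\cA$. Both remaining claims are clear for $\cA$. The complexes $N_c^*$, $B\otimes_DN_c^*$ and $(F_*N_c)^*$ lie in degrees $\leq-c$. So the claims follow for $N$ by letting $c$ grow.
\end{proof}

\begin{lemma}\label{lem.tor}
Let $P$ be a finitely generated $D$-module. Then $\rk\Tor_0^D(B,P)\geq p\rk P$, and $\rk\Tor_i^D(B,P)=0$ for $i\geq2$.
\end{lemma}

\begin{proof}
The endomorphism $F_*(u^p)$ of $F_*\cA$ is an isomorphism onto $F_*(\cJ^p\otimes\cA)=\cJ\otimes F_*\cA$, followed by the natural map. Hence right multiplication by $u^p$ on $B$ is injective with image $uB$. If $uP=0$, then $B\otimes_DP=(B/Bu)\otimes_{\overline D}P$ has cohomology killed by $u$. It follows that the ranks in the statement do not change if we modify $P$ by $u$-power torsion modules.

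We may thus replace $P$ with $\bigoplus_{i=0}^{p-1}u^i\overline P$, which multiplies all these ranks by $p$. Now $P$ is $u$-torsion free, and by Lemma \ref{lem.D} the module $P/uP$ has the same rank on each factor of $\overline D$. So the kernel of a surjection $D^s\to P$ is free modulo $u$, hence free. We obtain an exact sequence $0\to D^t\to D^s\to P\to0$. It shows that the higher $\Tor$ groups in the statement vanish, and that
\[
\rk\Tor_0^D(B,P)\geq(s-t)\rk B=p(s-t)\rk D=p\rk P.\qedhere
\]
\end{proof}

\begin{theorem}\label{thm.finite}
Let $M$ be admissible with a Frobenius of finite height. Then $H^j(M(\fS)/p^n)$ is nearly finite for all $j$ and $n$.
\end{theorem}

\begin{proof}
We may assume that $n=1$ and that $\varphi$ is normalized. Let $N$ be the restriction of $M$ to $\XB$. By Lemma \ref{lem.dual} there is a spectral sequence from $\Tor_i^D(B,H^j(N^*))$ to the cohomology of $(F_*N)^*$. By Lemma \ref{lem.tor}, all its differentials have image of rank $0$, and
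\[
\rk H^j((F_*N)^*)\geq p\rk H^j(N^*).
\]
On the other hand, the map $(F_*N)^*\to(F_*(\cI^rN))^*$ factors through $N^*$. Its cone has $u$-power torsion cohomology, because $F_*(N/\cI^r)$ is killed by a power of $\cI$. Hence
\[
\rk H^j((F_*N)^*)\leq\rk H^j(N^*).
\]
We conclude that $\rk H^j(N^*)=0$. So $H^j(N^*)$ is nearly finite for every $j$.

It remains to return from $N^*$ to $N$. Fix $j$. Since $H^{-j}(N^*)$ and $H^{1-j}(N^*)$ are nearly finite, there is a $c$ such that $u^cH^{-j}(N^*/u^s)$ is finite dimensional for all $s$. The ring $k[u]/u^s$ is self-injective, so this space is dual to $u^cH^j(\rho^*N/u^s)$. Put $H=H^j(\rho^*N)$ and take $s=c+1$. Then $u^cH/u^{c+1}H$ embeds into $u^cH^j(\rho^*N/u^s)$, so it is finite dimensional. As $u^cH$ is derived $u$-complete, it is finitely generated.
\end{proof}

\section{The \'etale realization}

In Sections 5.1--5.3, $M$ is admissible with a normalized Frobenius, and $r$ is as in Lemma \ref{lem.iterate}. We put $T^j=H^j(T(M))$ and $V^j=T^j[1/p]$.

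\subsection{Finiteness}
\begin{construction}\label{con.U}
Fix $j$ and $n$, and consider the nearly finite crystal $\cH=H^j(M(\fS)/p^n)$. Since $\varphi(\cH)\subset E\cH$, for each $c$ we have $\varphi^m(\cH)\subset u^c\cH$ for $m\gg0$. Let $\cU\subset\cH$ be the image of the linearization of $\varphi^m$, for one sufficiently large $m$. Then:
\begin{itemize}
\item $\cU$ is a $\varphi$-stable subcrystal, finitely generated and without $u$-torsion;
\item $\varphi$ is nilpotent on $\cH/\cU$, and topologically nilpotent on $\cU$ by the Artin--Rees lemma;
\item $F^*\cU\to\cU$ becomes an isomorphism after inverting $u$, because the images of the $\varphi^m$ stabilize in the finite length $\fS[1/u]$-module $\cH[1/u]$.
\end{itemize}
We write $\ell(\cU)$ for the length of $\cU[1/u]$ over $\fS[1/u]$.
\end{construction}

Let $M_\infty$ be the $p$-completion of the colimit of the $\Ainf$-complexes $\varphi_*^mM(\Ainf)$ along $\varphi$.

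\begin{proposition}\label{prop.etale}
The $\Z_p$-module $T^j$ is finitely generated, the action of $G_K$ on it is continuous, and $H^j(T(M)/p^n)$ has length $\ell(\cU)$ over $\Z_p$. There are equivariant isomorphisms
\[
H^j(M_\infty/p^n)=H^j(T(M)/p^n)\otimes W(\fm),\qquad H^j(M_\infty)=T^j\otimes W(\fm).
\]
The last group has no nonzero $G_K$-invariants.
\end{proposition}

\begin{proof}
We have $H^j(M(\Ainf)/p^n)=\cH\otimes_\fS\Ainf$. The module $\cU\otimes_\fS W(C^\flat)$ has finite length and $\varphi$ is bijective on it. As $C^\flat$ is algebraically closed, it equals $U\otimes W(C^\flat)$ for the finite group $U$ of fixed points, and $\varphi-1$ is surjective on it. Since $\varphi$ is nilpotent on $\cH/\cU$, we get $H^j(T(M)/p^n)=U$. This gives the length, and shows that $T^j$ is finitely generated. Evaluating the crystal $\cU$ on the prism $\Cont(G_K,\Ainf)$ shows that $G_K$ acts continuously on $U\otimes W(C^\flat)$, hence on $U$ and on $T^j$.

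The group $H^j(M_\infty/p^n)$ is the union of the $\varphi^{-m}(\cU\otimes_\fS\Ainf)$ inside $U\otimes W(C^\flat)$. The submodule $\cU\otimes_\fS\Ainf$ is a neighborhood of $0$ on which $\varphi$ is topologically nilpotent. So this union consists of the elements $x$ with $\varphi^m(x)\to0$, and these form $U\otimes W(\fm)$. The system $H^j(T(M)/p^n)$ is pro-isomorphic to $T^j/p^nT^j$, so we may pass to the limit over $n$.

For the last claim, filter $T^j$ by powers of $p$. It is then enough to know that $\fm^{G_L}=0$ for $L/K$ finite. This holds because a nonzero element of $L$ of positive valuation cannot have all its $p$-power roots in $L$.
\end{proof}

\subsection{A lower bound for the cokernel of Frobenius}
Let $\Lambda=W[[\varphi]]$ be the skew power series ring, which is noetherian. For a finitely generated $\Lambda$-module $P$ killed by a power of $p$, put
\[
\ind P=\length(P/\varphi P)-\length(P[\varphi]).
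\]
This invariant is additive and vanishes on modules of finite length. The $\varphi$-power torsion of $P$ has finite length, so $\ind P\geq0$. We also have $\length(P/\varphi^mP)\geq m\ind P$. A $W$-linear map commuting with $\varphi$ between finitely generated $\Lambda$-modules is $\Lambda$-linear, since such modules are $\varphi$-adically separated.

\begin{lemma}\label{lem.index}
The groups $\bH^i(M)$, $\bH^i(M/p^n)$ and $\bH^i(\cU)$ are finitely generated $\Lambda$-modules, and $\ind\bH^1(\cU)\geq e\,\ell(\cU)$.
\end{lemma}

\begin{proof}
We first compute the cone of $\varphi$ on $\RG(\XP,\cU)$. This map is the composite
\[
\RG(\XP,\cU)\to\RG(\XP,F^*\cU)\to\RG(\XP,\cU).
\]
The cone of $F^*\cU\to\cU$ has finite length. So the cone of the second arrow has $\chi=0$ by Lemma \ref{lem.basic}(1). By Proposition \ref{prop.nygaard} for $\cO_K$, the first arrow has the same cone as
\[
\cN^{\geq0}(\cO_K,\cU)/\cN^{\geq2}(\cO_K,\cU)\to\RG(\XP,F^*\cU/\cI^2).
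\]
The target has $\chi=0$, again by Lemma \ref{lem.basic}(1). The source is an extension of $\cU_0$ by $\cU_0\otimes\cN^1\Prism_{\cO_K}$. The latter has $\chi=0$, since $\cN^1\Prism_{\cO_K}$ is a perfect complex of rank $0$ by \eqref{eq.pieces}. The submodules $\cU[p^i]$ filter $\cU$ by vector bundles on $\XB$ of total rank $\ell(\cU)$. Each such bundle contributes a free $\cO_K/p$-module of the same rank to $\cU_0$, so $\chi(\cU_0)=e\,\ell(\cU)$. Altogether, the cone of $\varphi$ has cohomology of finite length and $\chi=-e\,\ell(\cU)$.

Now let $N$ be one of $M$, $M/p^n$ and $\cU$. Then $\bH^i(N)/\varphi\bH^i(N)$ is finitely generated over $W$. For $\cU$ we have just seen this. In the other two cases, Lemma \ref{lem.iterate} shows that it is a subquotient of $\bH^i(N/\cI^r)$, which is finitely generated by Lemma \ref{lem.basic}(4) and $p$-completeness.

Give $\bH^i(N)$ the inverse limit topology of Lemma \ref{lem.basic}(4). Then $\varphi$ is continuous. For each $c$, the image of $\varphi^m$ in $\bH^i(N/(p^c,\cI^c))$ is zero for $m\gg0$. Indeed, the map $F^{m*}N\to N$ factors through $\cI_mN$ in the first two cases, and through $\cI^cN$ for large $m$ in the third. So $\bH^i(N)$ is a $\Lambda$-module, and it is finitely generated by successive approximation.

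Finally, Lemma \ref{lem.basic}(2) gives $\ind\bH^0(\cU)-\ind\bH^1(\cU)=-e\,\ell(\cU)$.
\end{proof}

\begin{proposition}\label{prop.lower}
For all $m\geq1$, the rank of $\bH^{j+1}(M)/\varphi^m\bH^{j+1}(M)$ is at least $me\dim V^j$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem.basic}(2), the hypercohomology spectral sequence of $M/p^n$ gives an injection $\bH^1(\cH)\to\bH^{j+1}(M/p^n)$. The kernel of $\bH^1(\cU)\to\bH^1(\cH)$ is a quotient of $\bH^0(\cH/\cU)$, so it is killed by a power of $\varphi$. Hence
\[
\ind\bH^{j+1}(M/p^n)\geq\ind\bH^1(\cU)\geq e\,\ell(\cU)\geq en\dim V^j,
\]
where the last step uses Proposition \ref{prop.etale}.

Put $P=\bH^{j+1}(M)$. The quotient of $\bH^{j+1}(M/p^n)$ by $P/p^nP$ lies in the $p$-power torsion of the noetherian module $\bH^{j+2}(M)$. So there is a constant $c$ with $\ind(P/p^nP)\geq en\dim V^j-c$ for all $n$. Therefore
\[
\length\bigl(P/(p^n,\varphi^m)P\bigr)\geq m(en\dim V^j-c).
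\]
Divide by $n$ and let $n\to\infty$.
\end{proof}

\subsection{An upper bound}
Consider the Frobenius pullbacks of the $r$th thickening of the Hodge--Tate locus. We put
\[
\cQ_m=F^{m*}(\cO/\cI^r),\qquad L_m=\bH^{j+1}(M\otimes\cQ_m).
\]
By Lemma \ref{lem.basic}(4) and $p$-completeness, $L_m$ is a finitely generated $W$-module. Let $\mathcal{C}$ be the $p$-completion of the colimit of the complexes $\RG(\XP,M\otimes\cQ_m)$ along $\varphi$.

\begin{lemma}\label{lem.inject}
For $m\gg0$, the map $L_m[1/p]\to H^{j+1}(\mathcal{C})[1/p]$ is injective.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.iterate}, the cokernel of $\varphi^s\colon L_m\to L_{m+s}$ is a subquotient of
\[
\bH^{j+1}(M\otimes\cO/\cI_s^r\otimes\cQ_{m+s}).
\]
By Lemma \ref{lem.divides} below, $\cO/\cI_s^r\otimes\cQ_{m+s}$ is a module of finite length killed by $p^{2r}$. So this cokernel is killed by $p^{2r}$, for all $m$ and $s$.

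In particular the rank of $L_m$ is nonincreasing, and so it is constant for $m\gg0$. For such $m$, the torsion free quotients $\overline L_m$ inject into $\overline L=\varinjlim\overline L_m$, with cokernel killed by $p^{2r}$. Hence $\overline L$ is finite free over $W$. Suppose $x\in L_m$ maps to zero in $H^{j+1}(\mathcal{C})$. Then it maps to zero in $H^{j+1}(\mathcal{C}/p^n)$, and this group contains $(\varinjlim L_m)/p^n$. So the image of $x$ in $\overline L$ is divisible by every power of $p$, and $x$ is torsion.
\end{proof}

We used the following computation.

\begin{lemma}\label{lem.divides}
For $t\geq s\geq1$, the elements $E_s=E\varphi(E)\cdots\varphi^{s-1}(E)$ and $\varphi^t(E)$ generate an ideal of $\fS$ that contains $p$ and a power of $u$.
\end{lemma}

\begin{proof}
We have $E_s\equiv u^c\pmod p$ with $c=e(p^s-1)/(p-1)<ep^t$. So $u^{ep^t}\in pu\fS+E_s\fS$. Since $\varphi^t(E)-u^{ep^t}$ is $p$ times a unit, $\varphi^t(E)$ is $p$ times a unit modulo $E_s$.
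\end{proof}

\begin{lemma}\label{lem.galois}
The kernel of $H^{j+1}(\mathcal{C})[1/p]\to H^{j+1}(M_\infty/\xi^r)[1/p]$ is a subquotient of $H^1(G_K,V^j\otimes B^+_{\dR,r})$.
\end{lemma}

\begin{proof}
Let $S^\bullet$ be the $p$-completed \v Cech nerve of $\cO_K\to\cO_C$. For a quasiregular semiperfectoid $\cO_K$-algebra $S$, let $\mathcal{C}(S)$ be the $p$-completed colimit of the $(M\otimes\cQ_m)(\Prism_S)$. For $S=S^a$, these complexes are uniformly bounded below modulo $p$. Hence $\mathcal{C}=\Tot\mathcal{C}(S^\bullet)$.

If $S$ is an $\cO_C$-algebra, then $M(\Prism_S)$ is the base change of $M(\Ainf)$. The completed perfection of $\Prism_S$ is $\Ainf(S_{\mathrm{perfd}})$ \cite[Section 8]{BS22}. Therefore
\[
\mathcal{C}(S)=M_\infty/\xi^r\ \widehat\otimes_{\Ainf}\ \Ainf(S_{\mathrm{perfd}}).
\]
The map $S^a_{\mathrm{perfd}}\to\Cont(G_K^a,\cO_C)$ of perfectoid $\cO_C$-algebras is an isomorphism on generic fibers, hence an almost isomorphism. By Proposition \ref{prop.etale} we have $M_\infty/p=\fm\otimes_{\cO_C^\flat}M_\infty/p$, and tensoring with $\fm$ kills almost zero complexes. So we may replace $S^\bullet$ with $\Cont(G_K^\bullet,\cO_C)$.

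By Proposition \ref{prop.etale}, $H^b(M_\infty/\xi^r)=T^b\otimes W(\fm)/\xi^r$. This module has bounded $p$-power torsion, and it becomes $V^b\otimes B^+_{\dR,r}$ after inverting $p$. The $b$th cohomology of the $a$th term of our cosimplicial complex is thus $\Cont(G_K^a,T^b\otimes W(\fm)/\xi^r)$. We obtain a spectral sequence
\[
E_2^{ab}=H^a(G_K,V^b\otimes B^+_{\dR,r})\Rightarrow H^{a+b}(\mathcal{C})[1/p],
\]
whose edge map is the map in the statement. The terms with $a\geq2$ vanish by Tate--Sen theory \cite{Tat,Sen}.
\end{proof}

\subsection{The de Rham property}
\begin{theorem}\label{thm.deRham}
Let $M$ be admissible with a Frobenius of finite height. Then $H^j(T(M))$ is a finitely generated continuous $\Z_p$-representation of $G_K$, and $H^j(T(M))[1/p]$ is de Rham.
\end{theorem}

\begin{proof}
We may assume that $\varphi$ is normalized. The first claim is part of Proposition \ref{prop.etale}. Put $V=V^j$, $P=\bH^{j+1}(M)$ and $h=\dim_KH^1(G_K,V\otimes B^+_{\dR,r})$.

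By Lemma \ref{lem.iterate}, $P/\varphi^mP$ is a quotient of the image of $P$ in $\bH^{j+1}(M/\cI_m^r)$. The cone of $\cO/\cI_m^r\to\prod_{i<m}\cQ_i$ has finite length, by Lemma \ref{lem.divides}. So Proposition \ref{prop.lower} and Lemma \ref{lem.basic}(4) give
\begin{equation}\label{eq.count}
me\dim V\leq\sum_{i<m}\rank\im(P\to L_i).
\end{equation}

The composite $P\to L_i\to H^{j+1}(\mathcal{C})\to H^{j+1}(M_\infty/\xi^r)$ factors through the $G_K$-invariants of $H^{j+1}(M_\infty)$. It is therefore zero, by Proposition \ref{prop.etale}. By Lemmas \ref{lem.inject} and \ref{lem.galois}, the $i$th term of \eqref{eq.count} is at most $eh$ for $i\gg0$. Dividing \eqref{eq.count} by $m$ and letting $m\to\infty$, we find $\dim V\leq h$.

For a finite dimensional semilinear $C$-representation of $G_K$, the groups $H^0$ and $H^1$ have the same finite dimension over $K$, and they vanish after all but finitely many Tate twists \cite{Tat,Sen}. By d\'evissage, $h=\dim_K(V\otimes B^+_{\dR,r})^{G_K}$. For large $r$, this space equals $(V\otimes B_{\dR}^+)^{G_K}$. We were free to enlarge $r$, so $\dim_K(V\otimes B^+_{\dR})^{G_K}\geq\dim V$. Hence $V$ is de Rham.
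\end{proof}

\section{Applications: regular models and de Rham lattices}

\subsection{Regular models}
\begin{theorem}\label{thm.regular}
Let $Y$, $\cE$, $\mathbb{L}$ and $M$ be as in Theorem \ref{intro.regular}. Then $M$ is admissible, its Frobenius has finite height, and $T(M)=\RG(Y_C,\mathbb{L})$. Moreover $\cH=H^j(\RG_{\Prism}(Y/\fS,\cE)/p^n)$ is nearly finite, and
\[
\cH\otimes_\fS W(C^\flat)\cong H^j(Y_C,\mathbb{L}/p^n)\otimes_{\Z_p}W(C^\flat)
\]
compatibly with Frobenius.
\end{theorem}

\begin{proof}
Let $\Spf(R^\bullet)$ be the \v Cech nerve of a finite affine open cover of $Y$. Its terms are $d$-good for a single $d$, and $M$ is the crystal of Construction \ref{con.push}. Proposition \ref{prop.push} shows that $\varphi$ has finite height and identifies $T(M)$.

By Lemma \ref{lem.good}(3), the complexes $\RG((R^\bullet)^{\HT},\cE\{i\}/p)$ glue to a perfect complex on $Y\otimes\Fp$. Its cohomology is $H^*(X^{\HT},M\{i\}/p)$, which has finite length because $Y$ is proper. So $M$ is admissible by Lemma \ref{lem.basic}(3). Flat base change gives $M(\fS)=\RG_{\Prism}(Y/\fS,\cE)$, and $\cH$ is nearly finite by Theorem \ref{thm.finite}.

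For the last claim we must show that $\varphi$ is bijective on $\cH\otimes_\fS W(C^\flat)$. We may assume that $n=1$ and that $\varphi$ is normalized. We then have to prove that $\cU[1/u]=\cH[1/u]$, in the notation of Construction \ref{con.U}. For $N\in\cD(\XB)$ with a map $\varphi\colon N\to F_*N$, put
\[
\Phi(N)=\varinjlim_m\ (\rho^*F_*^mN)[1/u].
\]
If the cone of $\varphi$ is killed by a power of $\cI$, then $\Phi(N)=\rho^*N[1/u]$. This applies to $M/p$, by Proposition \ref{prop.push}(2). It also applies to $\cU$. Indeed, $\cU\to F_*F^*\cU=\cU\otimes F_*\cO$ has such a cone by Proposition \ref{prop.push}(2) for $R^\bullet=\cO_K$, and $F^*\cU\to\cU$ has a cone of finite length.

Next, $\Phi(\cH/\cU)=0$ because $\varphi$ is nilpotent on $\cH/\cU$. So $\Phi(\cH)=\cU[1/u]$, concentrated in degree $0$. By Lemma \ref{lem.dual}, $\Phi(N)$ lies in degrees $\geq a$ if $N\geq a$. Applying $\Phi$ to the truncations of $M/p$, we get
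\[
\cH[1/u]=H^j(\Phi(M/p))\cong\cU[1/u].
\]
The two spaces have the same dimension, so the inclusion $\cU[1/u]\subset\cH[1/u]$ is an equality.
\end{proof}

\begin{remark}
Together with Theorem \ref{thm.deRham}, this recovers the known fact that $H^j(Y_C,\mathbb{L})[1/p]$ is finite dimensional and de Rham. The argument works directly on the given model, without alterations.
\end{remark}

\subsection{De Rham lattices}
\begin{theorem}\label{thm.converse}
Let $T$ be a $G_K$-stable lattice in a de Rham representation. There is an admissible $M\in\cD(\XP)$ with a Frobenius of finite height such that $T(M)\cong T$.
\end{theorem}

\begin{proof}
By the $p$-adic monodromy theorem of Berger, Andr\'e, Kedlaya and Mebkhout \cite{Ber}, $T$ becomes semistable over a finite Galois extension $L/K$. Let $G=\Gal(L/K)$. Let $\varpi$ be a uniformizer of $L$, with Eisenstein polynomial $E_L$ over $W(k_L)$.

Du and Liu \cite{DL} proved that \'etale realization is an equivalence from $F$-crystals in vector bundles on the absolute log prismatic site of $\cO_L$ to lattices in semistable representations of $G_L$. Let $\cE_{\log}$ correspond to $T|_{G_L}$. By full faithfulness, the action of $G_K$ on $T$ makes $\cE_{\log}$ equivariant for $G$.

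We now set up a presentation of a root stack. Put
\[
R^0=\cO_L\langle x^{1/p^\infty},y^{\pm1}\rangle/(xy-\varpi)=W(k_L)\langle x^{1/p^\infty},y^{\pm1}\rangle/(E_L(xy)).
\]
The group $\mathbb{T}=\Spf(\Z_p\langle z^{\pm1/p^\infty}\rangle)$ acts on $\Spf(R^0)$ by $x^{1/p^s}\mapsto z^{1/p^s}x^{1/p^s}$ and $y\mapsto z^{-1}y$. An element $g\in G$ acts on $\cO_L$ in the usual way, fixes the $x^{1/p^s}$, and multiplies $y$ by $g(\varpi)/\varpi$. This defines an action of $H=G\times\mathbb{T}$ over $\cO_K$. Let $\Spf(R^\bullet)$ be the nerve of the action groupoid.

Each $R^m$ is $1$-good. Indeed, it is a $p$-completed filtered colimit of the regular rings obtained by keeping only $p^s$th roots of $x$ and of the coordinates $z$, and $dy$ generates its differentials modulo $p$. The maps between the $R^m$ have vanishing cotangent complex modulo $p$, because $H$ has vanishing cotangent complex modulo $p$.

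Let $(A,I)$ be a prism over $R^0$. The element $x$, with its system of roots, has a unique multiplicative lift $[x]\in A$, and $\delta([x])=0$. Give $A$ the log structure associated with $\mathbb{N}\to A$, $1\mapsto[x]$, and set $\delta_{\log}(1)=0$. Sending $1$ to $y^{-1}\varpi$ identifies its restriction to $A/I$ with the pullback of the log structure of $\cO_L$. In this way $(A,I)$ becomes an object of the log prismatic site of $\cO_L$.

The section $y^{-1}\varpi$ is fixed by $G$, and $\mathbb{T}$ multiplies it by $z$. The lift $[z]$ is a unit with $\delta([z])=0$. So the construction is equivariant for $H$, and $\cE_{\log}$ yields a compatible system $\cE$ of $F$-crystals on $R^\bullet$. Its \'etale realization is the pullback of $T$.

Let $M=f_*\cE$. Its Frobenius has finite height by Proposition \ref{prop.push}(1). A point of the generic fiber of $R^0$ with values in a perfectoid pair $(B,B^+)$ over $K$ is an embedding of $L$, together with an element $x^\flat\in B^{+\flat}$ such that $x^\sharp/\varpi$ is a unit of $B^+$. So this generic fiber is a $v$-torsor over $\mathrm{Spd}(K)$ under the generic fiber of $H$. By Proposition \ref{prop.push}(3) and $v$-descent, $T(M)=T$.

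It remains to prove that $M$ is admissible. By Lemma \ref{lem.good}(3), the complexes $\RG((R^\bullet)^{\HT},\cE\{i\}/p)$ form an $H$-equivariant perfect complex $P$ over $R^0/p$. The action of $\mathbb{T}$ is a grading by $\Z[1/p]$, and
\[
\RG(X^{\HT},M\{i\}/p)=\RG(G,P_0),
\]
where $P_0$ is the part of degree $0$. As a graded complex, $P$ is dualizable, hence compact. So it lies in the thick subcategory generated by the graded shifts of $R^0/p$. Each graded piece of $R^0/p=k_L[x^{1/p^\infty},y^{\pm1}]/(x^{\deg E_L})$ is finite dimensional over $k$. Hence $P_0$ is bounded with cohomology of finite length, and $\RG(G,P_0)$ has finite length in each degree. It lies in degrees $\geq0$ since $\cE$ is a vector bundle. We conclude by Lemma \ref{lem.basic}(3).
\end{proof}

\begin{remark}
The complex $M|_Z$ may be unbounded above, because of the cohomology of $G$. Using $\mathbb{T}$ in place of $H$ gives an admissible crystal of finite height that is bounded on $Z$, and whose \'etale realization $\mathrm{Ind}_{G_L}^{G_K}(T|_{G_L})$ contains $T$.
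\end{remark}

We finish by showing that both hypotheses of Theorem \ref{thm.deRham} are needed.

\begin{example}[Finite height without admissibility]\label{ex.one}
Let $T$ be a lattice in an arbitrary $p$-adic representation of $G_K$. Apply Construction \ref{con.push} to the $0$-good rings $R^m=\Cont(G_K^m,\cO_C)$ and to the $F$-crystal $T\otimes\cO$ with its diagonal descent datum. By Proposition \ref{prop.push}, we obtain a crystal with a Frobenius of finite height and with \'etale realization $T$.
\end{example}

\begin{example}[Admissibility without finite height]\label{ex.two}
Let $p$ be odd and $K=\mathbb{Q}_p(\zeta_p)$. Let $N$ be the direct image of the structure sheaf along the $q$-de Rham chart $\Spf(\Z_p[[q-1]])\to\XP$. It is admissible, since $\RG(Z,N\{i\})=k$. It carries a Frobenius and a commuting action of $\Gamma=\Gal(K(\mu_{p^\infty})/K)$. The \'etale realization depends only on the perfection of the chart, so $T(N)=\Cont(\Gamma,\Z_p)$.

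Let $\gamma$ be a topological generator of $\Gamma$ and $\lambda\in1+p\Z_p$. The fiber of $\gamma-\lambda$ on $N$ is admissible, and its \'etale realization is a character of $\Gamma$ sending $\gamma$ to $\lambda^{\pm1}$. This character is de Rham for only countably many $\lambda$.
\end{example}

\end{document}
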